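\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\LU}{\mathrm{LU}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Local uniformization in mixed characteristic via tilting}
\author{Claude}
\date{Autonomous unpublished manuscript}

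\begin{document}

\begin{abstract}
We reduce local uniformization in mixed characteristic to resolution of singularities in characteristic $p$, in every dimension and at every prime. Let $\Lambda$ be a discrete valuation ring of mixed characteristic with infinite perfect residue field $k$. We prove that: 1) local uniformization over $k$ implies that every henselian valuation ring over $\Lambda$ is a filtered union of regular finitely generated $\Lambda$-algebras, 2) log resolution over $k$ implies local uniformization over $\Lambda$ in Zariski's birational sense. The main tool is a version of N\'eron smoothening for non-discrete valuations, in which each blowup is borrowed from characteristic $p$. As an application, local uniformization over $k$ provides cdh covers by regular schemes for all $\Lambda$-schemes of finite type.
\end{abstract}

\maketitle
\tableofcontents

\section{Must everything be resolved three times?}

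Theorems on resolution of singularities tend to be proved once over $\Qb$, once over $\Fb_p$ and, about a decade later, once more over $\Zb$. Abhyankar treated surfaces in characteristic $p$ in 1956 \cite{Abh56} and arithmetic surfaces in 1965 \cite{Abh65}. Cossart and Piltant finished threefolds in characteristic $p$ in 2009 \cite{CP08,CP09} and arithmetic threefolds in 2019 \cite{CP19}. Each time, the arithmetic case needed its own proof.

A $p$-adic Hodge theorist would suggest tilting. The usual price of tilting is an infinitely ramified cover, which is too high for a birational problem. We show that, for local uniformization, one can tilt the valuation and leave the function field alone.

\subsection{Valuations and the statement of the main theorem}

Throughout, $\Lambda$ is a discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\pi$. Its residue field $k$ is infinite and perfect; for finite residue fields see \S\ref{ssec:Z}.

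\begin{defn}
A valuation ring $V$ which is a $\Lambda$-algebra is \emph{uniformizable} if every finitely generated $\Lambda$-subalgebra of $V$ lies in a regular finitely generated $\Lambda$-subalgebra of $V$. The \emph{transcendence degree} of $V$ is that of $\Frac V$ over the fraction field of the image of $\Lambda$.
\end{defn}

For a valuation of a function field, this says that every model is birationally dominated by one which is regular at the centre of the valuation. The following is the arithmetic form of the problem that Zariski solved in characteristic zero \cite{Zar40}.

\begin{con}[Local uniformization in mixed characteristic]\label{con:lu}
Every valuation ring over $\Lambda$ is uniformizable.
\end{con}

We compare it with two standard statements about varieties over $k$.
\begin{enumerate}
\item[$(\LU_n)$] Every valuation ring over $k$ of transcendence degree at most $n$ is uniformizable.
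\item[$(\Res_n)$] For every $k$-variety $X$ of dimension at most $n$ and every nonzero coherent ideal $I$, there is a proper birational morphism $Y\to X$ with $Y$ smooth and $I\Oc_Y$ invertible, such that the union of the exceptional locus and the zero set of $I\Oc_Y$ is a strict normal crossings divisor.
\end{enumerate}
The existence of any resolutions at all in dimension at most $n$ implies $(\LU_n)$. In particular $(\Res_n)$ does. Our main theorem reads as follows.

\begin{thm}\label{thm:main}
Let $V$ be a valuation ring over $\Lambda$ of transcendence degree at most $d$.
\begin{enumerate}
\item If $(\LU_{d+2})$ holds and $V$ is henselian, then $V$ is uniformizable.
\item If $(\Res_{d+2})$ holds, then $V$ is uniformizable.
\end{enumerate}
In particular, log resolution of singularities over $k$ implies Conjecture~\ref{con:lu}.
\end{thm}

There is no condition on $p$, on the ramification of $\Lambda$, or on the rank, residue field or defect of $V$. For a valued function field $K$, part (1) gives uniformization after a finite extension contained in the henselization of $K$, that is, on a Nisnevich neighbourhood of the valuation.

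\subsection{Relations to \cite{CP19} and \cite{JS26}}

To our knowledge, Conjecture~\ref{con:lu} is known for arbitrary valuations only on schemes of dimension at most three \cite{Abh65,Lip78,CP19}. In higher dimension there are results for special valuations, such as those of Knaf and Kuhlmann on Abhyankar places \cite{KK05}. There are also the alterations of de Jong \cite{dJ96} and Gabber \cite{ILO14}. These extend the function field, and the extension may be wildly ramified at the valuation. Part (1) allows no ramification, and part (2) allows no extension.

The situation over $k$ has changed recently. The report \cite{JS26} sketches a proof of resolution over perfect fields whose characteristic is large relative to the dimension. Remark~2 of that note records an anonymous Lean project containing a proof in arbitrary positive characteristic. Embedded resolution and principalization are claimed in \cite{Tia26}. We have not checked these works, and none of our proofs uses them. As reported, they concern varieties over a field. Theorem~\ref{thm:main} converts any such result into one in mixed characteristic, however it was proved. We do not know of an earlier implication of this kind.

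\subsection{N\'eron smoothening without a uniformizer}

Suppose that $V$ is discrete with uniformizer $t$, and that a $V$-point lies on a hypersurface $f=0$ in a regular scheme. N\'eron's method \cite[Chapter~3]{BLR90} is to blow up the centre of the point and divide $f$ by $t^2$. Vector fields acquire at most a simple pole, so the valuation of the gradient of $f$ drops, and after finitely many steps $f$ is a coordinate.

If $V$ has rank one and is not discrete, we replace $t$ by an element $\rho$ of very small valuation. The analogous blowup is now singular. However, it only depends on the situation modulo a small power of $\rho$, and there $p=0$. So we may resolve it in characteristic $p$ and try to lift the answer.

The difficulty is that a resolution may have a Jacobian far more divisible than $p$, and then the point does not lift. We avoid this by uniformizing a different valuation: the Gauss point of the ball of radius $|\rho|$ around the given point. \emph{Every} model of this Gauss point has inverse Jacobian bounded by $|\rho|^{-1}$. A general translation moves the model back to the given point. Each step thus needs only a fixed amount of $p$-adic precision, and since its output is smooth, the next step starts afresh.

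The ingredients have a history. Comparing characteristics through truncated valuation rings goes back to Krasner and Deligne \cite{Del84}, and we use tilting in the form of \cite{Sch12}. Newton's method is used as by Tougeron and Elkik \cite{Elk73}. The reduction to rank one follows Novacoski and Spivakovsky \cite{NS14}. To remove the henselization we approximate regular parameters by rational functions, an idea of Cossart and Piltant \cite[\S9]{CP08}. We produce the approximations by a finite-level variant of Scholze's approximation lemma \cite[\S6]{Sch12} and Tate's normalized trace \cite{Tat67}.

\subsection{A comment on what is not proved}

Theorem~\ref{thm:main} is an implication. We prove neither $(\LU_n)$ nor $(\Res_n)$, so Conjecture~\ref{con:lu} follows only to the extent that log resolution over $k$ is established. Our method works along one valuation, and does not give a global resolution over $\Lambda$.

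\subsection{Notation}

We write $\m_B$, $B^h$ and $\widehat B$ for the maximal ideal, henselization and completion of a local ring $B$. Maps between local rings are local $\Lambda$-algebra homomorphisms, and derivations are $\Lambda$-linear. Valuations are written additively and denoted by $v$. The ring $\Lambda$ is excellent. So a subalgebra of $V$ of finite type which is regular at the centre of $V$ becomes regular after inverting a unit of $V$. We use this without comment.

\section{Preliminaries}

\subsection{Charts}

A \emph{chart of dimension $n$} is the henselization $P$ of a smooth $\Lambda$-algebra of relative dimension $n$ at a prime containing $\pi$. It is regular, and $\pi\notin\m_P^2$. We put $\bar P=P/\pi$. Elements $y_1,\dots,y_n$ are \emph{coordinates} if the $dy_i$ form a basis of $\Omega_{P/\Lambda}$, and we write $\partial_i$ for the dual derivations. If $f\in\m_P$ and some $\partial_if$ is a unit, then $P/f$ is a chart of dimension $n-1$.

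The ring $P$ is ind-\'etale over $\Lambda[y]$. Hence a map from $P$ to a henselian local ring $B$ is the same as a map to the residue field of $B$ together with lifts of the images of the $y_i$. In particular, maps out of $P$ lift along surjections of henselian local rings. For $x\colon P\to B$ and $u\in(\m_B)^{\oplus n}$, let $x+u$ be the map which is congruent to $x$ modulo $\m_B$ and sends $y$ to $x(y)+u$. We have Taylor's formula
\begin{equation}\label{eq:taylor}
(x+u)(h)\equiv x(h)+\sum_i x(\partial_ih)\,u_i \pmod{(u_1,\dots,u_n)^2},
\end{equation}
since both sides are ring maps with the same reduction and the same values on $y$.

\begin{lem}[Translations]\label{lem:translate}
Let $r\in\m_P$ and $c\in\Lambda^n$, and suppose that $1+\sum c_i\partial_ir$ is a unit. Then $\tau=\id+rc$ is an automorphism of $P$. It preserves the ideal $(r)$, and $\tau^{-1}=\id+ru$ for some $u\in P^n$.
\end{lem}

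\begin{proof}
The given unit is the Jacobian determinant of $\tau$. So $\tau$ is a map between henselizations of \'etale $\Lambda[y]$-algebras. It is the identity on residue fields, hence an isomorphism. By \eqref{eq:taylor}, $\tau(r)$ is a unit multiple of $r$ and $\tau\equiv\id$ modulo $r$. The same then holds for $\tau^{-1}$.
\end{proof}

Let $\varphi\colon P\to Q$ be a map of charts of dimension $n$, with coordinates $y$ and $z$, and put $J_\varphi=(\partial\varphi(y_i)/\partial z_j)$. Let $B$ be a henselian local domain and $0\ne\delta\in\m_B$. We say that $\varphi$ is \emph{$\delta$-\'etale at} $a\colon Q\to B$ if $a(J_\varphi)N=\delta\cdot\mathrm{Id}$ for some matrix $N$ over $B$. This does not depend on the coordinates. It is enough to have this equation modulo $\delta\m_B$.

\begin{lem}[Newton's method]\label{lem:newton}
Suppose that $\varphi$ is $\delta$-\'etale at $a$, and that $B$ is $\epsilon$-adically complete for some $\epsilon\in\m_B$. Let $b\colon P\to B$ satisfy $b\equiv a\varphi\pmod{\delta^2\epsilon}$. Then there is a unique $a'\colon Q\to B$ with $a'\varphi=b$ and $a'\equiv a\pmod{\delta\epsilon}$. Moreover, $\varphi$ is $\delta$-\'etale at $a'$.
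\end{lem}

\begin{proof}
Put $a_1=a$ and $a_{m+1}=a_m+u_m$, where
\[
u_m=a(J_\varphi)^{-1}\bigl(b(y)-a_m\varphi(y)\bigr).
\]
If the error $b(y)-a_m\varphi(y)$ is divisible by $\delta^2\epsilon^m$, then $u_m$ is divisible by $\delta\epsilon^m$. As $a_m(J_\varphi)\equiv a(J_\varphi)$ modulo $\delta\epsilon$, formula \eqref{eq:taylor} shows that the next error is divisible by $\delta^2\epsilon^{m+1}$. So $a'=a+\sum u_m$ works. If $a'+u$ is another solution and $\delta\epsilon^m$ divides $u$, the same estimate shows that $\delta\epsilon^{m+1}$ divides $u$. Hence $u=0$. The last assertion holds because $a'\equiv a$ modulo $\delta\m_B$.
\end{proof}

\subsection{Discrete valuations and composite valuations}

Next, we dispose of the valuations for which no tilting is needed.

\begin{prop}[N\'eron]\label{prop:discrete}
A discrete valuation ring $V$ dominating $\Lambda$, in which $\pi\neq0$, is uniformizable.
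\end{prop}

\begin{proof}
Let $A\subset V$ be finitely generated and let $e$ be the ramification index. Map $\Lambda[X_1,\dots,X_N,t,w]/(\pi-t^ew)$ to $V$, sending the $X_i$ to generators of $A$ and $t$ to a uniformizer. Its local ring $R$ at the centre of $V$ is regular. If $x\colon R\to V$ is injective, we are done.

Otherwise choose $f\in\p=\ker x$ with $f\notin\p^2R_\p$. The residue field of $\p$ has characteristic zero, so there is a derivation $D\colon R\to V$ along $x$ with $Df\ne0$. Suppose that $f\in\m_R^2$. Replace $R$ by the local ring of $R[\m_R/t]$ at the centre of $V$, which is regular, and replace $(f,D)$ by $(f/t^2,x(t)D)$. The new derivation takes values in $V$, and $v(Df)$ has dropped by one. After finitely many steps $f\notin\m_R^2$. Now $R/f$ is regular, and we conclude by induction on the transcendence degree of $R$.
\end{proof}

\begin{prop}\label{prop:rank}
Let $\mathcal C$ be the class of all valuation rings over $\Lambda$ of transcendence degree at most $d$, or the class of the henselian ones. If the members of $\mathcal C$ of rank one are uniformizable, then all members are.
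\end{prop}

\begin{proof}
Members of $\mathcal C$ have finite rank, and we induct on it. Fields are uniformizable by generic regularity. Let $V\in\mathcal C$ have a prime $\Pf$ which is neither zero nor maximal. Then $V_\Pf$ and $V/\Pf$ lie in $\mathcal C$ and have smaller rank. Let $A\subset V$ be finitely generated. We enlarge $A$ in three steps, always writing $\p=A\cap\Pf$.

\emph{Step 1.} There is a regular finitely generated $A_1$ with $A\subset A_1\subset V_\Pf$. A generator of $A_1$ which is not in $V$ has its inverse in $V\smallsetminus\Pf$. Adjoining to $A$ the generators or their inverses, we may assume that $A_\p$ is regular.

\emph{Step 2.} Apply the induction hypothesis to $(V/\Pf)\cap\kappa(\p)$, or to its henselization in the henselian case. We get a regular finitely generated $B$ with $A/\p\subset B\subset V/\Pf$, such that $\Frac B=\kappa(\p)(\bar\theta)$ for some $\bar\theta\in B$ separable over $\kappa(\p)$. This extension can be nontrivial only in the henselian case. Then we lift the minimal polynomial of $\bar\theta$ to a monic polynomial over $A_\p$, and lift $\bar\theta$ to a root $\theta\in V_\Pf$. The ring $A_\p[\theta]$ is local and \'etale over $A_\p$, with residue field $\Frac B$. Adjoin to $A$ the element $\theta$, and lifts to $A_\p[\theta]$ of generators of $B$. These lie in $V$ because their residues lie in $V/\Pf$. Now both $A_\p$ and $A/\p=B$ are regular.

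\emph{Step 3.} Let $t_1,\dots,t_c\in\p$ be regular parameters of $A_\p$. Choose $s\in A\smallsetminus\p$ with $s\p\subset(t_1,\dots,t_c)$. The elements $t_i/s$ lie in $\Pf$. In $A'=A[t_1/s,\dots,t_c/s]$ they generate a prime of height $c$ with regular quotient $A/\p$. Hence $A'$ is regular at the centre of $V$.
\end{proof}

\section{Uniformization of non-discrete valuations}

We now treat the remaining case. In \S\S\ref{ssec:neron}--\ref{ssec:models}, $V_0$ is a non-discrete valuation ring of rank one and of transcendence degree at most $d$, with $0\ne\pi\in\m_{V_0}$. We put $V=V_0^h$, $K=\Frac V$ and $M=2d+7$.

\subsection{A non-discrete N\'eron theorem}\label{ssec:neron}

\begin{defn}
A \emph{marked chart} is a chart $P$ with a map $x\colon P\to V$ and elements $\rho\in\m_P$, $w\in P$, such that $x$ kills
\[
g=\pi-\rho^Mw.
\]
Since $g\equiv\pi$ modulo $\m_P^2$, the ring $R=P/g$ is regular. A \emph{model} of the marked chart is a local subring $R_0\subset R$, essentially of finite type over $\Lambda$, such that $\rho\in R_0$, $R_0^h=R$ and $x(R_0)\subset V_0$.
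\end{defn}

If $P$ has dimension $n$, then $\Frac R$ has transcendence degree $n-1$ over $\Frac\Lambda$. If $V_0=V$, every marked chart has a model. Our aim is to make $x\colon R\to V$ injective, which we do one dimension at a time.

\begin{thm}\label{thm:neron}
Assume either that $V_0=V$ and $(\LU_{d+2})$ holds, or that $(\Res_{d+2})$ holds. Let $P$ be a marked chart of dimension $n\le d+2$ which has a model, and suppose that $\ker x\ne(g)$. Then there is a marked chart of dimension $n-1$ which has a model, and whose image in $V$ contains $x(P)$.
\end{thm}

The proof is given in \S\ref{ssec:models}. The following lemma supplies its blowups, and is the only place in that proof where varieties over $k$ are resolved.

\begin{lem}[Borrowing a blowup]\label{lem:borrow}
Let $P$ be a chart of dimension $n$ with a map $x\colon P\to V$. Let $r\in\m_P$ be such that $s=x(r)$ satisfies $\pi\in s^3V$. Let $f,h\in P$ satisfy
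\[
x(f)=0,\qquad x(h)\in sV,\qquad x(\partial_if)\in sV\ \text{ for all } i.
\]
If $(\LU_n)$ holds, there are a chart $Q$ of dimension $n$ and maps $\varphi\colon P\to Q$ and $x'\colon Q\to V$, with $x'\varphi=x$, such that:
\begin{enumerate}
\item in $\bar Q$, the element $\varphi(r)$ divides $\varphi(h)$, and $\varphi(r)^2$ divides $\varphi(f)$;
\item $\varphi$ is $s$-\'etale at $x'$.
\end{enumerate}
If $(\Res_n)$ holds, we can also arrange that:
\begin{enumerate}
\item[(3)] in $\bar Q$, the element $\det J_\varphi$ divides $\varphi(r)^n$, and $\varphi(\m_P^N)\subset\varphi(r)\bar Q$ for some $N$;
\item[(4)] $\bar Q$ is the henselization of a finitely generated $k$-algebra $S$ at a prime, and for each $\zeta\in S$ there are $a,b\in P$ such that, in $\bar Q$, we have $\varphi(a)=\zeta\varphi(b)$ and $\varphi(b)$ is a product of divisors of $\varphi(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
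\emph{Step 1: tilting the point.} Let $\Oc$ be the valuation ring of the completion of an algebraic closure $\bar K$ of $K$. Its tilt $\Oc^\flat$ is the inverse limit of $\Oc/s^3$ along Frobenius. It is a complete valuation ring of rank one and characteristic $p$, and it surjects onto $\Oc/s^3$ \cite[Lemma~3.4]{Sch12}. As $k$ is perfect, $\Oc^\flat$ is a $k$-algebra and this surjection is $\Lambda$-linear.

Lift the reduction of $x$ to a map $x^\flat\colon P\to\Oc^\flat$, and put $s^\flat=x^\flat(r)$. Then
\begin{equation}\label{eq:tilt}
\Oc^\flat/(s^\flat)^3=\Oc/s^3.
\end{equation}
We say that maps from a chart to $\Oc$ and to $\Oc^\flat$ \emph{match} if they agree in this quotient. Every map to one of the two rings is matched by a map to the other. Being $s$-\'etale at a map to $\Oc$ is equivalent to being $s^\flat$-\'etale at a matching map.

\emph{Step 2: uniformizing the ball.} Write $P$ as the henselization of an \'etale $\Lambda[y]$-algebra $P_0$ from which $r,f,h$ come, with $\bar P_0=P_0/\pi$ a domain. Put $F=\Frac\bar P_0$. Let $\Oc^\flat\langle T\rangle$ be the $s^\flat$-adic completion of $\Oc^\flat[T_1,\dots,T_n]$. By \'etaleness there is a unique $k$-algebra homomorphism
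\[
x_T\colon\bar P_0\to\Oc^\flat\langle T\rangle,\qquad y_i\mapsto x^\flat(y_i)+s^\flat T_i,
\]
which is congruent to $x^\flat$ modulo $s^\flat$. It is injective on $k[y]$, hence on $\bar P_0$. The Gauss norm therefore defines a valuation ring $W$ of $F$ containing $\bar P_0$.

Taylor's formula applies to $x_T$. It gives
\[
x_T(r)\equiv s^\flat\Bigl(1+\sum_i x^\flat(\partial_ir)T_i\Bigr)\pmod{(s^\flat)^2},
\]
so $x_T(r)$ has norm $|s^\flat|$. It also shows that $s^\flat$ divides $x_T(h)$ and $x_T(\partial_if)$, and that $(s^\flat)^2$ divides $x_T(f)$. Thus
\begin{equation}\label{eq:list}
h/r,\quad \partial_if/r,\quad f/r^2\quad\text{lie in } W.
\end{equation}
Under $x_T$, the derivation $s^\flat\partial_i$ corresponds to $\partial/\partial T_i$, which does not increase the Gauss norm. Hence
\begin{equation}\label{eq:bounded}
r\,\partial_i\xi/\xi\in W\qquad\text{for all }\xi\in F^\times.
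\end{equation}

By $(\LU_n)$ there is a smooth $k$-algebra $S\subset W$ containing $\bar P_0$ and the elements \eqref{eq:list}. Let $S^+$ be generated over $S$ by the $r\partial_i\xi$, where $\xi$ runs through finitely many generators of $S$. Then $r\partial_i(S)\subset S^+$, and $S^+\subset W$ by \eqref{eq:bounded}.

\emph{Step 3: moving back to the point.} Write finitely many generators of $S^+$ as fractions $a/b$ with $a,b\in\bar P_0$. As $k$ is infinite, we can choose $c\in\Lambda^n$ with the following two properties. First, $1+\sum c_i\partial_ir$ is a unit of $P$. Second, for each denominator $b$, the value of $x_T(b)$ at $T=c$ has absolute value equal to the Gauss norm of $x_T(b)$. Indeed, each condition asks that a nonzero polynomial does not vanish at the reduction of $c$.

Let $\tau=\id+rc$ be the automorphism of Lemma~\ref{lem:translate}. Evaluating $x_T$ at $c$ gives $x^\flat\tau$. By the choice of $c$, this map extends from $\bar P_0$ to a homomorphism $\alpha\colon S^+\to\Oc^\flat$.

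The henselization of $S$ at the centre of $\alpha$ is $\bar Q$ for some chart $Q$, since smooth algebras lift locally. We regard $\alpha$ also as a map $Q\to\Oc^\flat$. The inclusion $\bar P_0\subset S$ induces a map $P\to\bar Q$, which we lift to $\psi\colon P\to Q$. Then $\alpha\psi=x^\flat\tau$. Put
\[
\varphi=\psi\tau^{-1},\qquad\text{so that}\qquad\alpha\varphi=x^\flat.
\]
Writing $\tau^{-1}=\id+ru$, we have
\[
\tau^{-1}(h)\equiv h\pmod r,\qquad \tau^{-1}(f)\equiv f+r\sum_i u_i\partial_if\pmod{r^2}.
\]
Moreover $\varphi(r)$ is a unit multiple of $\psi(r)$. So (1) follows from \eqref{eq:list}.

Choose coordinates $z$ on $Q$ which reduce to elements of $S$. Modulo $\pi$, the matrix $rJ_\psi^{-1}$ has entries $r\partial_iz_j\in S^+$. Hence $\psi$ is $s^\flat$-\'etale at $\alpha$. As $\tau$ is an automorphism, so is $\varphi$.

\emph{Step 4: untilting.} Let $a\colon Q\to\Oc$ match $\alpha$. Then $a\varphi\equiv x$ modulo $s^3$. Lemma~\ref{lem:newton}, with $\delta=\epsilon=s$, gives $x'\colon Q\to\Oc$ such that $x'\varphi=x$, $x'\equiv a$ modulo $s^2$, and $\varphi$ is $s$-\'etale at $x'$. We must show that $x'$ takes values in $V$.

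We claim that $x'$ is the only map $x''\colon Q\to\Oc$ with $x''\varphi=x$ at which $\varphi$ is $s$-\'etale. Let $\beta\colon Q\to\Oc^\flat$ match $x''$. Lemma~\ref{lem:newton} gives $\beta'\equiv\beta$ modulo $(s^\flat)^2$ with $\beta'\varphi=x^\flat$, and so $\beta'\psi=\alpha\psi$. Thus $\alpha$ and $\beta'$ define two $\Frac(\Oc^\flat)$-points of the \'etale locus of $\Spec S\to\Spec\bar P_0$ with the same image. This morphism is birational, so it is an open immersion on its \'etale locus. Hence $\beta'=\alpha$ on $S$, and therefore on $Q$. By \eqref{eq:tilt}, $x''\equiv a$ modulo $s^2$, and the uniqueness in Lemma~\ref{lem:newton} proves the claim.

Since $x'(\det J_\varphi)\neq0$, the map $\varphi$ is ind-\'etale at $\ker x'$. So the values of $x'$ are algebraic over $K$. As $V$ is henselian, $\mathrm{Gal}(\bar K/K)$ acts on $\Oc$. It fixes $x'$ by the claim. Hence $x'(Q)\subset K\cap\Oc=V$, which proves (2).

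\emph{Step 5: using log resolution.} Assume $(\Res_n)$. We choose $S$ more carefully. Add to \eqref{eq:list} the elements $\mu^N/r$, where $\mu$ runs through generators of the centre of $x$ in $\bar P_0$. They lie in $W$ for large $N$. Take a log resolution of $\Spec\bar P_0$ for the product of $(r)$ and of the ideals generated by the numerator and denominator of each of these fractions. Its local ring at the centre of $W$ contains all the fractions.

Near that centre, choose \'etale coordinates $z$ such that the normal crossings divisor is $z_1\cdots z_m=0$, and write $dy_1\cdots dy_n=j\,dz_1\cdots dz_n$. Both $r$ and $j_{\log}=jz_1\cdots z_m$ are monomials up to units. By \eqref{eq:bounded},
\[
r^n/j_{\log}=\det(r\partial_iz_l)/(z_1\cdots z_m)\in W.
\]
The monomial ideal $(r^n,j_{\log})$ becomes invertible after a sequence of blowups of intersections of two boundary components \cite{Gow05}. Such blowups preserve the sheaf of logarithmic $n$-forms, so they preserve $j_{\log}$ up to a unit. At the new centre of $W$, the element $j_{\log}$ divides $r^n$, and so does the new Jacobian $j$. Let $\Spec S$ be a small affine neighbourhood of this centre, and run Steps 3 and 4. Then (3) holds for $\psi$, hence for $\varphi$.

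For (4), write $\zeta=a_0/b_0$ with $a_0,b_0$ coprime in the local ring of $\bar P_0$ at the centre of $x$. Consider a prime factor of $b_0$ in the local ring of $S$ at the centre of $\alpha$. If it did not divide $r$, then $\Spec S\to\Spec\bar P_0$ would be \'etale, hence a local isomorphism, at its generic point, and $\zeta$ would have a pole there. So $b_0$ is a product of divisors of $r$ in $\bar Q$. Lifts of $\tau(a_0)$ and $\tau(b_0)$ to $P$ serve as $a$ and $b$.
\end{proof}

\subsection{Construction of models}\label{ssec:models}

A lift of a birational map need not be birational. The next lemma shows that, given (3) and (4), our lift is nevertheless the henselization of a birational map.

Let $P$ be a marked chart of dimension $n\le d+2$, and apply Lemma~\ref{lem:borrow} with $h=\rho$. Then $Q$ is marked by $x'$, $\varphi(\rho)$ and $\varphi(w)$. Put $R'=Q/\varphi(g)$, and write $r$ also for $\varphi(r)$. In $R'$ we have $\pi\in(r,\pi)^M\subset(r^M)+\pi\m_{R'}$ by (1). Hence
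\begin{equation}\label{eq:deep}
\pi\in r^MR',\qquad\varphi(\rho)\in rR'.
\end{equation}

\begin{lem}[Restoring birationality]\label{lem:model}
Suppose that (3) and (4) of Lemma~\ref{lem:borrow} hold. For every model $R_0$ of $P$, there is a model $R_0'$ of $Q$ containing $\varphi(R_0)$.
\end{lem}

\begin{proof}
Note that $M\ge2n+3$. We first prove the following claim.
\begin{equation}\label{eq:claim}
\parbox{0.85\textwidth}{Every $\zeta\in S$ is congruent modulo $r^2R'$ to an element $\varphi(a_1)/\varphi(b_1)$ of $R'$, where $a_1,b_1\in R_0$ and $x(b_1)\ne0$.}
\end{equation}
Take $a,b$ as in (4), with $\varphi(b)=u_1\cdots u_l$ in $\bar Q$ and each $u_i$ dividing $r$. Lift $\zeta$ and the $u_i$ to $Q$. By \eqref{eq:deep}, the $u_i$ still divide $r$ in $R'$. Put $u=u_1\cdots u_l$, and fix a power $q=p^m\ge l$.

\emph{Step 1: extracting roots.} Let $y$ and $z$ be coordinates on $P$ and $Q$. The rings $P_q=P[y^{1/q}]$ and $Q_q=Q[z^{1/q}]$ are charts with reductions $\bar P^{1/q}$ and $\bar Q^{1/q}$. Lift the map between these reductions induced by $\varphi$ to $\varphi_q\colon P_q\to Q_q$. Let $T$ be the completion of $Q_q/\varphi_q(g)$. It is a regular local ring, and $\pi\in r^MT$ by the argument for \eqref{eq:deep}.

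Let $\iota_0\colon Q\to T$ be the natural map. The maps $\iota_0\varphi$ and $\varphi_q|_P$ agree modulo $\pi$, and $\varphi$ is $r^n$-\'etale at $\iota_0$ by (3). Lemma~\ref{lem:newton}, with $\delta=r^n$ and $\epsilon=r^3$, gives
\[
\iota\colon Q\to T,\qquad\iota\varphi=\varphi_q|_P,\qquad\iota\equiv\iota_0\pmod{r^{n+3}}.
\]
The map $\iota$ kills $\varphi(g)$, so it makes $T$ an algebra over $\widehat{R'}$. Modulo $r^{n+3}$, the structure map is the completion of $\bar Q\to\bar Q^{1/q}$. So $T$ is finite over $\widehat{R'}$. Both rings are regular of the same dimension, so $T$ is free, of rank $q^n$.

\emph{Step 2: bounding the conductor.} The ring $E=\widehat{R'}\otimes_PP_q$ is free over $\widehat{R'}$ on the monomials $y^{\nu/q}$ with $0\le\nu_i<q$. The maps $\iota$ and $\varphi_q$ define $E\to T$. We show that this map is injective and that
\begin{equation}\label{eq:conductor}
r^nT\subset E.
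\end{equation}
Write $y$ also for $\varphi(y)$; it is a $p$-basis of $\Frac\bar Q$. Expand $\xi\in\bar Q$ as $\xi=\sum_\nu\xi_\nu^qy^\nu$. In terms of the Cartier operator $C$ on $n$-forms,
\[
\xi_\nu\,dy_1\cdots dy_n=C^m\Bigl(\xi\prod_iy_i^{q-1-\nu_i}\,dy_1\cdots dy_n\Bigr)\in\bar Q\,dz_1\cdots dz_n.
\]
So $\det(J_\varphi)\,\xi_\nu\in\bar Q$. By (3), $r^n$ kills the cokernel of $\bar Q[y^{1/q}]\to\bar Q^{1/q}$. The cokernel $H$ of $E\to T$ therefore satisfies $r^nH\subset r^{n+3}H$, and $r^nH=0$ by Nakayama's lemma. As $E$ and $T$ are free of the same rank, $E\to T$ is injective.

\emph{Step 3: approximation.} Choose lifts $A,B\in P_q$ of $a^{1/q},b^{1/q}\in\bar P^{1/q}$, and lifts $Z,U_i\in Q_q$ of $\zeta^{1/q},u_i^{1/q}\in\bar Q^{1/q}$. We compute in $T$. Since $U_i^q\equiv u_i$ modulo $r^{n+3}$ and $u_i$ divides $r$, the product $U=U_1\cdots U_l$ satisfies
\[
U^q\in u\,(1+r^{n+2}T).
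\]
In particular $U^q$ divides $r^q$, so $U$ divides $r$. Modulo $\pi$ we have $\varphi_q(B)\equiv U$ and $\varphi_q(A)\equiv UZ$. Hence $\varphi_q(B)/U\equiv1$ and $\varphi_q(A)/U\equiv Z$ modulo $r^{M-1}$. Taking $q$th powers and using \eqref{eq:conductor}, we get
\[
\varphi_q(A^q)\in u\,(\zeta+r^2E),\qquad\varphi_q(B^q)\in u\,(1+r^2E).
\]
Let $a_1,b_1\in R$ be the coefficients of $1$ in $A^q$ and $B^q$, with respect to the basis $y^{\nu/q}$. Then
\[
\varphi(a_1)\in u\,(\zeta+r^2\widehat{R'}),\qquad\varphi(b_1)\in u\,(1+r^2\widehat{R'}).
\]
By (3) and \eqref{eq:deep}, these conditions only depend on $a_1$ and $b_1$ modulo a power of $\m_R$. So we may take $a_1,b_1\in R_0$. By faithful flatness, $\varphi(b_1)$ divides both $\varphi(a_1)$ and $r^l$ in $R'$. This proves \eqref{eq:claim}.

\emph{Step 4: the model.} Adjoin to $\varphi(R_0)$ the fractions \eqref{eq:claim} attached to finitely many generators of $S$. Normalize, and localize at the centre of $R'$. This gives a normal local ring $R_0'\subset R'$, essentially of finite type over $\Lambda$, which surjects onto $R'/\m_{R'}^2=\bar Q/\m_{\bar Q}^2$. So $\widehat{R_0'}\to\widehat{R'}$ is surjective, and its source is a domain by excellence.

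Let $\kappa$ be the common residue field, and let $t\le n-1$ be the transcendence degree of $\varphi(R_0)$ over $\Lambda$. The dimension formula gives
\[
\dim R_0'=1+t-\trdeg_k\kappa\ \le\ n-\trdeg_k\kappa=\dim R'.
\]
Hence $t=n-1$ and $\widehat{R_0'}=\widehat{R'}$. As $R'$ is the henselization of a local ring essentially of finite type over $R_0'$, it follows that $(R_0')^h=R'$.

Finally, $t=n-1$ means that $\varphi$ is injective on $R_0$. The localization of $R_0$ at $\ker x$ is normal and contains our fractions, so it contains $R_0'$. Therefore $x'(R_0')\subset V\cap\Frac V_0=V_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neron}]
Let $R_0$ be a model. The domain $R$ is algebraic over $R_0$, so $x$ is not injective on $R_0$. As in Proposition~\ref{prop:discrete}, some element of the kernel has nonzero image under a derivation $R_0\to V$. This derivation extends to $R=R_0^h$. We obtain $f\in P$ and a derivation $D\colon P\to V$ along $x$ such that
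\begin{equation}\label{eq:data}
x(f)=0,\qquad Dg=0,\qquad Df\ne0,
\end{equation}
and such that the ideal $fR$ is extended from a model.

If some $\partial_if$ is a unit, then $P/f$ is the required marked chart. Otherwise we choose $r\in\m_P$ as follows.
\begin{enumerate}
\item[(A)] If $x(\rho)$ divides every $x(\partial_if)$, put $r=\rho$.
\item[(B)] If not, renumber so that $x(\partial_1f)$ has the least valuation, and put $r=\partial_1f$.
\end{enumerate}
In both cases $s=x(r)$ divides $x(\rho)$, so Lemma~\ref{lem:borrow} applies with $h=\rho$. By (1) and \eqref{eq:deep}, we can write
\begin{equation}\label{eq:divide}
\varphi(f)=r^2f_1+e\,\varphi(g),\qquad f_1,e\in Q.
\end{equation}
Then $x'(f_1)=0$. The marked chart $Q$ has a model $R_0'$ containing the image of the previous model. This is clear if $V_0=V$, and is Lemma~\ref{lem:model} otherwise. By (2), for each derivation $D_0\colon P\to V$ along $x$, there is a derivation $D_0'\colon Q\to V$ along $x'$ with $D_0'\varphi=sD_0$.

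\emph{Case} (A). Take $D_0=D$. Then $D_0'\varphi(g)=0$, and \eqref{eq:divide} gives $sDf=s^2D_0'f_1$. The ideal $f_1R'=(\varphi(f)R':\rho^2)$ is extended from $R_0'$. So $(Q,f_1,D_0')$ is again a set of data as in \eqref{eq:data}, and
\[
v(D_0'f_1)=v(Df)-v(x(\rho)).
\]
We start over with these data. The element $x(\rho)$ never changes, the left side is nonnegative, and $v$ has rank one. So case (A) occurs only finitely often.

\emph{Case} (B). Take $D_0=x\partial_1$. Then \eqref{eq:divide} gives
\[
s^2=s^2D_0'f_1+x'(e)\,s\,x(\partial_1g).
\]
Here $x(\partial_1g)$ is divisible by $x(\rho)^{M-1}$, hence by $s^2$. So $D_0'f_1$ is a unit, and some partial derivative of $f_1$ is a unit. Thus $Q/f_1$ is a marked chart of dimension $n-1$, and its image in $V$ contains $x(P)$.

It remains to find a model. The ring $R'/f_1$ is a domain in which $\rho\ne0$, and $r$ divides $\rho$ in $R'$. Hence $f_1R'$ is the saturation of $\varphi(f)R'$ with respect to $\rho$, and is extended from an ideal of $R_0'$. The quotient of $R_0'$ by this ideal is a model of $Q/f_1$.
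\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:rank}, it suffices to treat a valuation ring $V_0$ of rank one. If $\pi$ is a unit in $V_0$, we use resolution in characteristic zero \cite{Hir64}. If $\pi=0$ in $V_0$, we use $(\LU_d)$. By Proposition~\ref{prop:discrete}, we are left with the situation of \S\ref{ssec:neron}.

The value group is dense, so there is $\rho_0\in\m_{V_0}$ with $\pi\in\rho_0^MV_0$. Map $\Lambda[\rho,w]$ to $V_0$ by $\rho\mapsto\rho_0$ and $w\mapsto\pi/\rho_0^M$. Henselizing gives a marked chart of dimension $2$ with a model.

Call a marked chart \emph{embedded} if $\ker x=(g)$. An embedded marked chart has dimension at most $d+1$. By repeated use of Theorem~\ref{thm:neron}, a marked chart of dimension at most $d+2$ with a model can be replaced by an embedded one with a model, without shrinking its image in $V=V_0^h$.

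Given an embedded $P$ with a model and $a\in V_0$, map $P[X]$ to $V$ by $X\mapsto a$ and henselize. This is a marked chart of dimension at most $d+2$ with a model, so we can replace it by an embedded one. Adding generators one at a time, we see that any finitely generated $A\subset V_0$ lies in the ring $R\subset V$ of an embedded marked chart with a model $R_0$.

The ring $R=R_0^h$ is a filtered union of local rings which are essentially \'etale over $R_0$, hence regular. One of them, say $R_1$, contains $A$. If $V_0=V$, this finishes the proof.

In general, let $R_2\subset R_1$ be the local ring of the normalization of $R_0[A]$ at the centre of $V$. It lies in $V_0$. The map $\widehat{R_2}\to\widehat{R_1}=\widehat{R_0}$ is surjective, and its source is a domain by excellence. The rings $R_2$ and $R_0$ have the same residue field and transcendence degree, hence the same dimension. So this map is an isomorphism, and $R_2$ is regular. This proves (1) and (2).

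For the last assertion, let $A$ be a finitely generated subalgebra of any valuation ring $V$ over $\Lambda$, and apply (2) to $V\cap\Frac A$.
\end{proof}

\section{Applications}

We record two consequences which need only the weaker hypothesis.

\subsection{Regular schemes and the cdh topology}

\begin{cor}\label{cor:cdh}
Assume $(\LU_n)$ for all $n$. On the category of separated $\Lambda$-schemes of finite type:
\begin{enumerate}
\item for every $X$, the regular $X$-schemes generate a cdh covering sieve of $X$;
\item a morphism of cdh sheaves of sets which is bijective on regular schemes is an isomorphism.
\end{enumerate}
\end{cor}

\begin{proof}
Let $V$ be a henselian valuation ring over $\Lambda$. For any finitely generated $A\subset V$, the henselization of $V\cap\Frac A$ is a subring of $V$ of finite transcendence degree. So Theorem~\ref{thm:main}(1) shows that $V$ is a filtered union of regular finitely generated $\Lambda$-algebras. Hence every map $\Spec V\to X$ factors through a regular $X$-scheme, and the stalk of a sheaf at $V$ is a colimit of its values on regular schemes. Both assertions follow, because henselian valuation rings form a conservative family of points of the cdh site \cite{GK15}.
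\end{proof}

\subsection{Arithmetic schemes}\label{ssec:Z}

We used that $k$ is infinite only to choose the translation in Lemma~\ref{lem:borrow}. Over $\Zb$, this costs an unramified extension of the constants.

\begin{cor}
Assume local uniformization over $\bar\Fb_p$ in all dimensions. Then every strictly henselian valuation ring $V$ of residue characteristic $p$ is a filtered union of regular finitely generated $\Zb$-algebras.
\end{cor}

\begin{proof}
The ring $V$ is an algebra over the strict henselization $\Lambda$ of $\Zb_{(p)}$. As in the previous proof, a given finite subset of $V$ lies in a regular finitely generated $\Lambda$-subalgebra $B$. Write $B=B_0\otimes_{\Lambda_0}\Lambda$, where $\Lambda_0\subset\Lambda$ is \'etale over $\Zb$, the algebra $B_0$ is finitely generated over $\Lambda_0$, and the given subset comes from $B_0$. At the centre of $V$, the local ring of $B$ is faithfully flat over that of $B_0$. So the latter is regular and embeds in $V$. Inverting one element of $B_0$ gives the required subring.
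\end{proof}

\begin{rem}[Large characteristic]
Theorem~\ref{thm:main} uses its hypothesis only in dimension at most $d+2$. Suppose that $n$-dimensional varieties over perfect fields can be resolved whenever $p>c(n)$, as sketched in \cite{JS26}, with $c$ increasing. Then part (1) applies in transcendence degree $d$ whenever $p>c(d+2)$, however ramified $\Lambda$ is.
\end{rem}

\end{document}
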